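\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\def\RR{\mathbb{R}}
\def\TT{\mathbb{T}}
\def\SO{\mathrm{SO}_3(\RR)}
\def\Ad{\mathrm{Ad}}
\def\d{\,\mathrm{d}}
\def\e{\mathbf{1}}
\def\id{\mathrm{id}_G}
\def\cF{\mathcal{F}}
\def\cH{\mathcal{H}}

\title[The Riesz--Sobolev inequality in compact semisimple groups]{The sharp Riesz--Sobolev inequality and measure growth in compact semisimple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a compact connected group with no circle quotient. We prove the sharp upper bound for $\int_C\e_A*\e_B$ whenever each of $\mu(A),\mu(B),\mu(C)$ is at most the sum of the other two minus twice their product. This covers three sets of any common measure up to $1/2$, and no smallness or symmetry is assumed. The bound is attained in $\SO$ by preimages of spherical caps, and in Lie groups all cases of equality come from this example. The method also gives
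\[
\mu(A^2)\geq \tfrac{10}{3}\,\mu(A)(1-\mu(A))\qquad\text{for }\mu(A)\le 1/2,
\]
where the strong Breuillard--Green conjecture predicts the constant $4$. In $\SO$ we obtain the constant $4$ on average over any circle of translates.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of the main results}
Let $G$ be a compact connected group with Haar probability measure $\mu$, and let $A,B,C\subseteq G$ be measurable, with measures $a,b,c$. The quantity
\[
T(A,B,C)=(\mu\times\mu)\{(g_1,g_2)\in A\times B: g_1g_2\in C\}
\]
measures how many products from $AB$ fall in $C$. For unit vectors $u,v\in\RR^3$, the \emph{tube}
\[
D_a(u,v)=\{g\in\SO:\langle u,gv\rangle\geq 1-2a\}
\]
has measure $a$. We put $J(a,b,c)=T(D_a(u,u),D_b(u,u),D_c(u,u))$. Our main result is that tubes are extremal.

\begin{theorem}\label{thm:main}
Suppose $G$ has no quotient isomorphic to $\TT=\RR/\mathbb Z$, and
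\begin{equation}\label{eq:range}
a\leq b+c-2bc,\qquad b\leq c+a-2ca,\qquad c\leq a+b-2ab.
\end{equation}
Then $T(A,B,C)\leq J(a,b,c)$.
\end{theorem}

Geometrically, \eqref{eq:range} says that the spherical triangle whose sides are the radii of the three tubes has no obtuse angle. It holds when $A=B=C$ and $a\le 1/2$. So, for every $a\in(0,1/2]$, the product of two random elements of a set of measure $a$ stays in the set with probability at most $J(a,a,a)/a^2$, and this is best possible. The bound tends to $1-3\sqrt3/(4\pi)$ as $a\to0$ and equals $1-1/\pi$ at $a=1/2$, whereas an arc of $\TT$ achieves $3/4$. Condition \eqref{eq:range} also holds when $B=C$ and $a\le b\le 1/2$. There the theorem gives the least possible average of $\mu(gB\setminus B)$ over $g\in A$, which is an edge-isoperimetric inequality for all Cayley graphs of these groups.

For $\RR^n$ the corresponding statement is the Riesz--Sobolev inequality, whose cases of equality were found by Burchard~\cite{Bur}. For compact connected abelian groups it is due to Christ and Iliopoulou~\cite{CI}, and the extremal sets come from arcs of $\TT$. Satomi~\cite{Sat} proved one-dimensional comparisons of this kind for nonabelian groups, but these do not detect semisimplicity. If $G=\SO$ and $C$ is assumed to be a tube, Theorem~\ref{thm:main} is a case of the rearrangement inequality of Baernstein and Taylor~\cite{BT}; see~\cite{ON} for a stable version. For three arbitrary sets, the earlier bounds that use semisimplicity and that we know of are mixing estimates~\cite{Gow,EKLM}, which are not exact.

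The Kemperman Inverse Problem, solved by Jing and Tran~\cite{JT}, asks when equality holds in Kemperman's inequality $\mu(AB)\ge\min\{1,a+b\}$ from~\cite{Kem}. We answer the same question for Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:equal}
Suppose $G$ is a compact connected semisimple Lie group, $a,b,c\in(0,1)$ satisfy \eqref{eq:range}, and $T(A,B,C)=J(a,b,c)$. Then there are a continuous surjective homomorphism $\rho:G\to\SO$ and unit vectors $u,v,w$ such that, up to null sets,
\[
A=\rho^{-1}(D_a(u,v)),\qquad B=\rho^{-1}(D_b(v,w)),\qquad C=\rho^{-1}(D_c(u,w)).
\]
\end{theorem}

We turn to product sets. Jing and Tran~\cite{JT} proved that in a compact semisimple Lie group, $\mu(A^2)\geq 2a+\eta a(1-2a)$ for $a\le1/2$, with a very small absolute constant $\eta>0$. For $a<10^{-10^{1560}}$ they obtained $\mu(A^2)\ge(2+10^{-12})a$. The limit $a\to0$ is now understood: Jing, Tran and Zhang~\cite{JTZ} showed that the least doubling in $\SO$ tends to $4$, and Machado~\cite{Mac} found the limit in every compact connected Lie group. For sets of all sizes, the \emph{strong Breuillard--Green conjecture} of~\cite{JTZ} predicts that open subsets of $\SO$ with $a\le1/2$ satisfy
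\begin{equation}\label{eq:BG}
\mu(A^2)\geq 4a(1-a).
\end{equation}
This would follow from Theorem~\ref{thm:main} if \eqref{eq:range} could be dropped. We do not prove \eqref{eq:BG} in general. Our argument does extend beyond \eqref{eq:range} with a small error, and this gives \eqref{eq:BG} up to a factor $5/6$, for all sizes and all groups at once.

\begin{theorem}\label{thm:growth}
Suppose $G$ has no quotient isomorphic to $\TT$.
\begin{enumerate}[\rm (i)]
\item If $\id\notin ABC$ and $0<a,b\le c$, then
\[
1-c> a+b-2ab+\tfrac43\sqrt{a(1-a)b(1-b)}.
\]
\item If $a\le1/2$ and $A^2$ is measurable, then
\[
\mu(A^2)\geq\max\big\{\tfrac{10}3\,a(1-a),\ 2a+\tfrac56\,a(1-2a)\big\}.
\]
\end{enumerate}
\end{theorem}

Thus one can take $\eta=5/6$, while tubes show that $\eta\le2$. By (i), a product-free subset of $G$ has measure less than $3/10$, and $\SO$ contains one of measure $1/4$. The exact constant in \eqref{eq:BG} appears after averaging over a single circle.

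\begin{theorem}\label{thm:average}
Let $K\le\SO$ be a circle subgroup. Let $A,B\subseteq\SO$ be nonempty, both compact or both open, with $a+b\le1$. Then
\[
\int_K\mu(AkB)\d k\geq a+b-2ab+2\sqrt{a(1-a)b(1-b)}.
\]
In particular, \eqref{eq:BG} holds if $a\le 1/2$ and the group $\{(g,g'):gA=Ag'\}$ is infinite.
\end{theorem}

\subsection{Overview of the proof of Theorem~\ref{thm:main}}
Let $M_G(a,b,c)$ be the supremum of $T$ for prescribed measures. We compare $M_G$ with $J$ by a maximum principle in the variables $a,b,c$. The idea of bounding an extremal profile through the second variation of its optimizers comes from isoperimetry~\cite{BP}. The use of a Hessian identity for the model function is reminiscent of the proof of Borell's theorem by Mossel and Neeman~\cite{MN}.

\subsection*{Step 1: Maximizers}
Fix $C$ and maximize over $A$ and $B$, adding a small entropy term so that the maximizers become smooth functions. The substitution $(A,B)\mapsto(Ag,g^{-1}B)$ preserves $T$. Hence every element of the Lie algebra gives a null vector of the second variation, possibly zero.

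\subsection*{Step 2: A dichotomy}
Suppose these null vectors span a space of dimension at most $2$. Then the maximizers come from the sphere $S^2$, and their gradients point uniformly in all directions of a plane. This gives a differential inequality which $J$ satisfies with equality, so such pairs never do better than tubes. Suppose instead that the dimension is at least $3$. Then an operator with kernel in $[0,1]$ has a singular value of multiplicity at least $3$, and its Hilbert--Schmidt norm bounds that singular value. This is the multiplicity trick of Sarnak and Xue~\cite{SX} and Gowers~\cite{Gow}, applied here to the boundaries of the optimal sets. It gives a second differential inequality, which is stronger than the first when the relevant angle of the triangle lies between $\pi/3$ and $2\pi/3$.

\subsection*{Step 3: A barrier}
The second inequality is too weak for nearly degenerate triangles, and a maximum principle has to cover those as well. We add to $J$ an explicit correction which vanishes in the range \eqref{eq:range}. The corrected function reaches the trivial bound $ab$ before the second inequality ceases to be useful.

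\subsection{Structure of the paper}
Section~\ref{sec:prelim} contains some reductions, and Section~\ref{sec:example} computes the derivatives of $J$. Step~1 is Section~\ref{sec:max}. Step~2 occupies Sections~\ref{sec:circle} and~\ref{sec:dich}, and Theorem~\ref{thm:average} is proved in the first of these. Step~3 is Section~\ref{sec:barrier}. Theorems~\ref{thm:main} and~\ref{thm:growth} are proved in Section~\ref{sec:proofs}, and Theorem~\ref{thm:equal} in Section~\ref{sec:inverse}.

\subsection{Notation and convention}
Integrals over compact groups are taken against Haar probability measure, and $\sigma$ is the invariant probability measure on $S^2$. We write $\check f(g)=f(g^{-1})$, and $\cF(a)$ is the set of measurable $f:G\to[0,1]$ with integral $a$. Letter subscripts on $J,W,\varphi,t$ denote partial derivatives. To $a,b,c\in[0,1]$ we attach angles $\alpha,\beta,\gamma\in[0,\pi]$ and the numbers
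\begin{gather*}
x=\cos\alpha=1-2a,\qquad y=\cos\beta=1-2b,\qquad z=\cos\gamma=1-2c,\\
X=\sin\alpha,\qquad Y=\sin\beta,\qquad Z=\sin\gamma.
\end{gather*}
We use $(a,b,c)$ and $(x,y,z)$ as two coordinate systems on one cube. In its interior we set
\[
t=\frac{xy-z}{XY},\qquad \Delta=1-x^2-y^2-z^2+2xyz=X^2Y^2(1-t^2).
\]
A function on the cube is \textbf{symmetric} if it is unchanged by permuting $x,y,z$ and by changing the signs of two of them.

\section{Preliminaries}\label{sec:prelim}

For bounded functions on $G$, put $T(f_1,f_2,f_3)=\iint f_1(g_1)f_2(g_2)f_3(g_1g_2)\d g_1\d g_2$. Changes of variables give
\begin{equation}\label{eq:perm}
T(f_1,f_2,f_3)=T(\check f_1,f_3,f_2)=T(f_3,\check f_2,f_1).
\end{equation}
Let $M_G(a,b,c)$ be the supremum of $T$ over $\cF(a)\times\cF(b)\times\cF(c)$. Clearly $0\le M_G\le ab$.

\begin{lemma}\label{lem:MG}
The function $M_G-abc$ is continuous and symmetric, and it vanishes on the boundary of the cube.
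\end{lemma}
\begin{proof}
By rescaling $f$ or $1-f$, each $f\in\cF(a)$ can be moved into $\cF(a')$ at an $L^1$ cost of $|a-a'|$. So $M_G$ is Lipschitz. If one of the three functions is constant, then $T$ is the product of the three integrals. This gives the boundary values, and also the identity $T(f_1,f_2,f_3)-abc=T(f_1-a,f_2-b,f_3-c)$. The right side is unchanged when two of the $f_i$ are replaced by $1-f_i$. Permutations are handled by \eqref{eq:perm}.
\end{proof}

\begin{lemma}\label{lem:Lie}
If $G$ has no quotient isomorphic to $\TT$, then $M_G=\sup_Q M_Q$, where $Q$ ranges over the semisimple Lie quotients of $G$, including the trivial one.
\end{lemma}
\begin{proof}
By the Peter--Weyl theorem, three given functions are approximated in $L^1$ by their averages over a closed normal subgroup $N$ with $G/N$ a Lie group. A compact connected Lie group with no circle quotient is semisimple.
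\end{proof}

\begin{lemma}\label{lem:codim}
Let $G$ be a compact connected semisimple Lie group, and $H$ a proper closed connected subgroup of codimension at most $2$. Then $H=\rho^{-1}(K)$ for a continuous surjective homomorphism $\rho:G\to\SO$ and a circle subgroup $K$. There are finitely many such $H$ up to conjugacy.
\end{lemma}
\begin{proof}
Let $V$ be the orthogonal complement of $\mathfrak h$ in $\mathfrak g$ for an invariant inner product. If $[\mathfrak h,V]=0$, then $\mathfrak h$ is an ideal of codimension $1$ or $2$, which is impossible. So $\dim V=2$, and $\mathfrak h\to\mathfrak{so}(V)$ is onto. Its kernel is an ideal of $\mathfrak h$ commuting with $V$, hence an ideal of $\mathfrak g$ of codimension $3$. The corresponding quotient of $G$ is $\mathrm{SU}_2$ or $\SO$. The image of $H$ in it is a maximal torus, so it contains the center, and dividing by the center gives $\rho$. Finally, $\mathfrak g$ has finitely many ideals, and all circles in $\SO$ are conjugate.
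\end{proof}

\section{The example in $\SO$}\label{sec:example}

If $g_1,g_2\in\SO$ are independent and uniform, then $g_1u$ and $g_1g_2u$ are independent and uniform on $S^2$. Hence, for independent uniform points $v_1,v_2,v_3\in S^2$,
\begin{equation}\label{eq:J}
J(a,b,c)=\mathbb P\big(\angle(v_1,v_2)\le\alpha,\ \angle(v_2,v_3)\le\beta,\ \angle(v_1,v_3)\le\gamma\big).
\end{equation}
Let $\Gamma=\arccos(-t)$ if $|t|\le1$, $\Gamma=0$ if $t<-1$, and $\Gamma=\pi$ if $t>1$. When $\Delta>0$, this is the angle opposite $\gamma$ in the spherical triangle with sides $\alpha,\beta,\gamma$.

\begin{lemma}\label{lem:J}
The function $J-abc$ is continuous and symmetric, zero on the boundary of the cube, and positive inside. Inside the cube, $J<ab$ whenever $\gamma<\alpha+\beta$. For fixed $c\in(0,1)$, the function $J$ is $C^2$ on $(0,1)^2$, with
\begin{equation}\label{eq:Hess}
J_{aa}=-\frac YX\,\frac{\sin\Gamma}{\pi},\qquad J_{bb}=-\frac XY\,\frac{\sin\Gamma}{\pi},\qquad J_{ab}=\frac\Gamma\pi .
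\end{equation}
\end{lemma}
\begin{proof}
Continuity, the boundary values and the inequality $J<ab$ are clear from \eqref{eq:J}. For symmetry, permute the $v_i$ or replace one of them by its antipode.

Let $\ell(\alpha)$ be the measure of the intersection of two caps of radii $\beta$ and $\gamma$ whose centers are at distance $\alpha$. Conditioning on $v_1,v_2$ gives $J_a=\ell(\alpha)$. Parametrize the boundary of the first cap by the angle $\omega$ measured from the direction of the second center. By the law of cosines, the part inside the second cap is $|\omega|<\Gamma$, up to a null set. Enlarging the first cap gives $J_{ab}=\Gamma/\pi$. Moving it away from the second center gives its boundary the normal velocity $-\cos\omega$, so
\[
\ell'(\alpha)=-\frac{Y}{4\pi}\int_{-\Gamma}^{\Gamma}\cos\omega\d\omega=-\frac{Y\sin\Gamma}{2\pi}.
\]
Since $\mathrm da=\frac12X\d\alpha$, we get $J_{aa}$, and $J_{bb}$ follows by symmetry. In particular $J-abc$ is concave in $a$, and strictly concave near $x=yz$, where $\Delta=Y^2Z^2$. So it is positive inside the cube.
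\end{proof}

\section{Regularized maximizers}\label{sec:max}

In this section, $G$ is a compact connected Lie group with an invariant inner product on $\mathfrak g$, $K$ is a closed subgroup, and $c\in(0,1)$. Later $K$ will be a circle or trivial. A \textbf{kernel} is a measurable function $h:G\times K\to[0,1]$ with integral $c$. We set
\[
L_h(f_1,f_2)=\int_K\int_G\int_G f_1(g_1)f_2(g_2)\,h(g_1kg_2,k)\d g_1\d g_2\d k .
\]
The \textbf{profile} of a nonempty family $\cH$ of kernels is
\[
M(a,b)=\sup\{L_h(f_1,f_2):h\in\cH,\ f_1\in\cF(a),\ f_2\in\cF(b)\}.
\]
If $f_1$ or $f_2$ is constant, then $L_h(f_1,f_2)=abc$. As in Lemma~\ref{lem:MG}, $M$ is continuous and equals $abc$ on the boundary of the square. For smooth $f$, define $\nabla f,\nabla'f:G\to\mathfrak g$ by
\[
\langle\nabla f(g),\xi\rangle=\tfrac{\mathrm d}{\mathrm dr}\big|_{r=0}f(g\exp(r\xi)),\qquad
\langle\nabla' f(g),\xi\rangle=\tfrac{\mathrm d}{\mathrm dr}\big|_{r=0}f(\exp(-r\xi)g).
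\]

\begin{proposition}\label{prop:max}
Suppose $\varphi$ is $C^2$ near $P_0\in(0,1)^2$, the function $M-\varphi$ has a local maximum at $P_0$, and $\varphi_{aa},\varphi_{bb}<0$ at $P_0$. For each small $\varepsilon>0$ there are a smooth kernel $h$ within $L^1$ distance $\varepsilon$ of a member of $\cH$, smooth $f_1,f_2:G\to(0,1)$, smooth $w_1,w_2:G\to(0,\infty)$, and real numbers $s_0,\theta_0$ with the following properties.
\begin{enumerate}[\rm (i)]
\item As $\varepsilon\to0$, we have $(\int f_1,\int f_2)\to P_0$, $L_h(f_1,f_2)\to M(P_0)$,
\[
s_0\to\sqrt{\varphi_{aa}(P_0)\varphi_{bb}(P_0)},\qquad\text{and}\qquad\theta_0\to\varphi_{ab}(P_0).
\]
\item For all $g_1,g_2\in G$,
\begin{align*}
\nabla f_1(g_1)&=w_1(g_1)\iint \Ad_k\nabla'f_2(g)\,h(g_1kg,k)\d g\d k,\\
\nabla' f_2(g_2)&=w_2(g_2)\iint \Ad_k^{-1}\nabla f_1(g)\,h(gkg_2,k)\d g\d k.
\end{align*}
\item For all bounded probability densities $u_1,u_2$ on $G$,
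\[
\Big(\int\frac{u_1^2}{w_1}\int\frac{u_2^2}{w_2}\Big)^{1/2}\geq s_0+|L_h(u_1,u_2)-\theta_0|.
\]
\end{enumerate}
\end{proposition}
\begin{proof}
Add a constant to $\varphi$ so that $\varphi(P_0)=M(P_0)$. Choose a closed disk $\mathcal D\subseteq(0,1)^2$ centered at $P_0$ on which $M\le\varphi$, and let $\widetilde\varphi(P)=\varphi(P)+|P-P_0|^4$. Take a member of $\cH$ that attains $M(P_0)$ to within $\varepsilon$. Convolving it with a smooth probability density on $G\times K$ gives a smooth kernel $h$ within distance $\varepsilon$. This changes $L$ by at most $\varepsilon$ on $[0,1]$-valued functions.

Let $\mathrm{Ent}(r)=-r\log r-(1-r)\log(1-r)\in[0,1]$. We maximize
\[
\Phi(f_1,f_2)=L_h(f_1,f_2)-\widetilde\varphi(P)+\varepsilon\int\mathrm{Ent}(f_1)+\varepsilon\int\mathrm{Ent}(f_2),\qquad P=\Big(\int f_1,\int f_2\Big),
\]
over $[0,1]$-valued pairs with $P\in\mathcal D$. These pairs form a weakly compact subset of $L^2\times L^2$. On it, $L_h$ is weakly continuous because it is given by a Hilbert--Schmidt operator. The entropy terms are concave and norm continuous, so they are weakly upper semicontinuous. Hence a maximizer exists, and it satisfies
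\[
-2\varepsilon\le\Phi(f_1,f_2)\le3\varepsilon-|P-P_0|^4.
\]
So $P\to P_0$ and $L_h(f_1,f_2)\to M(P_0)$. Let $Q$ be the Hessian of $\widetilde\varphi$ at $P$. For small $\varepsilon$, the point $P$ is interior to $\mathcal D$ and $Q_{11},Q_{22}<0$. With $s_0=\sqrt{Q_{11}Q_{22}}$ and $\theta_0=Q_{12}$, we have (i).

Let $F(g_1)=\iint f_2(g)h(g_1kg,k)\d g\d k$, which is smooth. Among functions with the same integral, $f_1$ maximizes $\int(Ff_1+\varepsilon\,\mathrm{Ent}(f_1))$. By pointwise strict concavity,
\[
f_1=\big(1+e^{(r_0-F)/\varepsilon}\big)^{-1},
\]
where $r_0$ is the constant giving the correct integral. So $f_1$ is smooth with values in $(0,1)$, and $\nabla f_1=w_1\nabla F$ with $w_1=f_1(1-f_1)/\varepsilon$. By invariance of Haar measure,
\[
F(g_1\exp(r\xi))=\iint f_2\big(\exp(-r\Ad_k^{-1}\xi)g\big)\,h(g_1kg,k)\d g\d k.
\]
Differentiating gives the first identity in (ii). The second is obtained in the same way, with $w_2=f_2(1-f_2)/\varepsilon$.

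For (iii), put $s_i=\int u_i^2/w_i$ and $\theta=L_h(u_1,u_2)$. The function $(r_1,r_2)\mapsto\Phi(f_1+r_1u_1,f_2+r_2u_2)$ has a local maximum at the origin. Therefore
\[
\begin{pmatrix}s_1+Q_{11}&Q_{12}-\theta\\ Q_{12}-\theta&s_2+Q_{22}\end{pmatrix}
\]
is positive semidefinite. By the Cauchy--Schwarz inequality,
\[
\sqrt{s_1s_2}\geq\sqrt{Q_{11}Q_{22}}+\sqrt{(s_1+Q_{11})(s_2+Q_{22})}\geq s_0+|\theta-\theta_0|.\qedhere
\]
\end{proof}

\section{Averaging over a circle}\label{sec:circle}

In this section, $G=\SO$, $K$ is a circle subgroup, and $M$ is the profile of a family of kernels.

\begin{proposition}\label{prop:circle}
Let $\varphi$ and $P_0=(a,b)$ be as in Proposition~\ref{prop:max}, and suppose $M(P_0)>abc$. Then, at $P_0$,
\begin{equation}\label{eq:pde}
\sqrt{\varphi_{aa}\varphi_{bb}}\leq\frac{\sin(\pi\varphi_{ab})}{\pi}.
\end{equation}
\end{proposition}
\begin{proof}
Apply Proposition~\ref{prop:max}. Let $V\subseteq\mathfrak g$ be the plane orthogonal to the Lie algebra of $K$. Let $n_1,n_2$ be the projections of $\nabla f_1,\nabla'f_2$ to $V$. For small $\varepsilon$, neither $f_i$ is constant, by (i). As $V$ generates $\mathfrak g$, the numbers $m_i=\int|n_i|$ are positive. Since $\Ad_k$ commutes with the projection to $V$, (ii) gives
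\[
\int\frac{|n_1|^2}{w_1}=\int\frac{|n_2|^2}{w_2}=\iiint\langle n_1(g_1),\Ad_kn_2(g_2)\rangle\,h(g_1kg_2,k)\d g_1\d g_2\d k.
\]
Take $u_i=|n_i|/m_i$, and let $\mathbb E$ denote expectation for the probability measure $u_1(g_1)u_2(g_2)\d g_1\d g_2\d k$. Let $\omega$ be the angle from $n_1(g_1)$ to $\Ad_kn_2(g_2)$. The left side of (iii) is then $\mathbb E[h\cos\omega]$, and $\theta:=L_h(u_1,u_2)=\mathbb E[h]$.

Now $\Ad_k$ is a uniformly random rotation of $V$, so $\omega$ is uniform. As $0\le h\le1$,
\[
\mathbb E[h\cos\omega]\leq\mathbb E(\cos\omega-\cos\pi\theta)_++\theta\cos\pi\theta=\frac{\sin\pi\theta}{\pi}\leq\frac{\sin\pi\theta_0}{\pi}+|\theta-\theta_0|.
\]
By (iii), $s_0\le\sin(\pi\theta_0)/\pi$. Let $\varepsilon\to0$.
\end{proof}

\begin{theorem}\label{thm:circle}
For every kernel $h$ and all $f_1\in\cF(a)$, $f_2\in\cF(b)$, we have $L_h(f_1,f_2)\le J(a,b,c)$.
\end{theorem}
\begin{proof}
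Let $M$ be the profile of $\{h\}$, and suppose $M>J(\cdot,\cdot,c)$ somewhere. Put $\varphi=J+\delta a(1-a)+\delta b(1-b)$. For small $\delta>0$, the function $M-\varphi$ has a positive maximum. It is attained at an interior point, where $M>J>abc$. By \eqref{eq:Hess}, $\varphi_{aa}$ and $\varphi_{bb}$ are negative and
\[
\sqrt{\varphi_{aa}\varphi_{bb}}>\frac{\sin\Gamma}{\pi}=\frac{\sin(\pi\varphi_{ab})}{\pi}.
\]
This contradicts \eqref{eq:pde}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:average}]
Let $h(g,k)=\e_{AkB}(g)$. This is the indicator of a compact or open set, with integral $c=\int_K\mu(AkB)\d k\ge\max\{a,b\}$. We may assume $a,b>0$ and $c<1$. Since $L_h(\e_A,\e_B)=ab$, Theorem~\ref{thm:circle} and Lemma~\ref{lem:J} give $\gamma\ge\alpha+\beta$. This is the stated inequality.

If the closed group $\{(g,g'):gA=Ag'\}$ is infinite, it contains a circle. If the second projection of this circle is nontrivial, call it $K$; then each $AkA$ is a translate of $A^2$. Otherwise the first projection is a circle $K$ with $KA=A$. In both cases $\mu(AkA)=\mu(A^2)$ for all $k\in K$.
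\end{proof}

\section{Symmetry from the second variation}\label{sec:dich}

In this section, $G$ is a compact connected semisimple Lie group, and we apply Section~\ref{sec:max} with the trivial subgroup. So a kernel is an element $h\in\cF(c)$, and $L_h(f_1,f_2)=T(f_1,f_2,h)$.

\begin{definition}
A $C^2$ function $\varphi(a,b)$ is \textbf{strict} at a point if, at that point,
\[
\varphi_{aa}<0,\qquad\varphi_{bb}<0,\qquad\varphi_{aa}\varphi_{bb}>\tfrac1{36},\qquad3\varphi_{aa}\varphi_{bb}+\big(\varphi_{ab}-\tfrac12\big)^2>\tfrac14 .
\]
\end{definition}

\begin{proposition}\label{prop:dich}
Let $M$ be the profile of a family of kernels. Suppose $M-\varphi$ has a local maximum at $P_0=(a,b)\in(0,1)^2$, and $\varphi$ is strict there. Then, for small $\varepsilon$, there is a closed connected subgroup $H$ of codimension at most $2$ such that the functions $f_1$ and $f_2$ of Proposition~\ref{prop:max} are right and left $H$-invariant respectively. Moreover, $M(P_0)\le J(a,b,c)$.
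\end{proposition}
\begin{proof}
Let $N_i=\int w_i$, and let $\nu_i$ be the probability measure with density $u_i=w_i/N_i$. Put $s=(N_1N_2)^{-1/2}$ and $\theta=L_h(u_1,u_2)\in[0,1]$. By Proposition~\ref{prop:max}(iii),
\begin{equation}\label{eq:s}
\delta:=s-s_0\geq|\theta-\theta_0|.
\end{equation}

Let $\mathcal K:L^2(\nu_2)\to L^2(\nu_1)$ be the integral operator given by $h(g_1g_2)-\theta$. For $\xi\in\mathfrak g$, set
\[
\phi_\xi=\langle\nabla f_1,\xi\rangle/w_1,\qquad\psi_\xi=\langle\nabla'f_2,\xi\rangle/w_2 .
\]
These have mean zero for $\nu_1$ and $\nu_2$ respectively, by invariance of Haar measure. So Proposition~\ref{prop:max}(ii) reads
\[
\phi_\xi=N_2\,\mathcal K\psi_\xi,\qquad\psi_\xi=N_1\,\mathcal K^*\phi_\xi .
\]
In particular, $\phi_\xi=0$ if and only if $\psi_\xi=0$. Let $H$ be the identity component of the right stabilizer of $f_1$, and let $m$ be its codimension. Its Lie algebra is $\{\xi:\phi_\xi=0\}$, so $f_2$ is left $H$-invariant. The functions $\psi_\xi$ form a space of dimension $m$ on which $\mathcal K^*\mathcal K=s^2$. Therefore
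\[
ms^2\leq\|\mathcal K\|_{\mathrm{HS}}^2=\iint h(g_1g_2)^2\d\nu_1(g_1)\d\nu_2(g_2)-\theta^2\leq\theta(1-\theta).
\]

Suppose $m\ge3$. With $\vartheta=|\theta-\frac12|\le\frac12$, we get $3s^2+\vartheta^2\le\frac14$. For small $\varepsilon$ we have $s_0>\frac16$, so \eqref{eq:s} gives
\[
3s_0^2+\big(\theta_0-\tfrac12\big)^2\leq3s_0^2+(\vartheta+\delta)^2=3s^2+\vartheta^2-2\delta(3s_0+\delta-\vartheta)\leq\tfrac14.
\]
For small $\varepsilon$ this contradicts strictness. Hence $m\le2$.

If $H=G$, then $f_1$ is constant, and $L_h(f_1,f_2)\le J(\int f_1,\int f_2,c)$ by Lemma~\ref{lem:J}. Otherwise $H=\rho^{-1}(K)$ as in Lemma~\ref{lem:codim}, and $f_i=\bar f_i\circ\rho$. Let $\bar h$ be the average of $h$ over the fibers of $\rho$. Since $\bar f_1$ is right $K$-invariant,
\[
L_h(f_1,f_2)=\int_K\iint_{\SO^2}\bar f_1(g_1)\bar f_2(g_2)\bar h(g_1kg_2)\d g_1\d g_2\d k .
\]
By Theorem~\ref{thm:circle}, this is again at most $J(\int f_1,\int f_2,c)$. Let $\varepsilon\to0$.
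\end{proof}

\section{A barrier}\label{sec:barrier}

This section involves only calculus. On the open cube, define
\[
W=\frac{X^3Y^3}{4\pi Z^2}\,\chi(t),\qquad\chi(t)=\frac{t^2(1-t^2)}{14}.
\]
Let $W^+$ be the continuous function equal to $W$ where $t\ge0$ and to $0$ where $t\le0$. We work on
\[
\Omega=\{1>x\ge y\ge|z|\},\qquad\Omega'=\Omega\cap\{t\le4/5\},
\]
and use the abbreviations
\[
p=\frac{X^2}{Z^2},\qquad q=\frac{Y^2}{Z^2},\qquad\kappa=\frac{X^2Y^2}{Z^2},\qquad\lambda=\frac{zXY}{Z^2}.
\]

\begin{lemma}\label{lem:elem}
On $\Omega$ we have $p,q,\kappa\in(0,1]$, $t\ge-1/2$, and
\[
p+q=1+\kappa(1-t^2)-2\lambda t,\qquad-\kappa t\leq\lambda\leq\frac1{2(1+t)}.
\]
\end{lemma}
\begin{proof}
The first claim holds because $X\le Y\le Z\le1$. Since $z\le y$ and $y/Y\le x/X$,
\[
-t\le\frac{y(1-x)}{XY}\le\frac{x(1-x)}{X^2}=\frac{x}{1+x}\le\frac12.
\]
The identity follows from $x^2+y^2=Z^2+2xyz-\Delta$ and $xy=z+XYt$. Next, $\lambda+\kappa t=xyXY/Z^2\ge0$. The last inequality is trivial if $z\le0$. If $z>0$, then $(1+t)XY=XY+xy-z\le1-z$, so $(1+t)\lambda\le z/(1+z)\le1/2$.
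\end{proof}

We first locate where $J+W$ crosses the trivial bound.

\begin{lemma}\label{lem:gap}
On $\Omega$, we have $J+W>ab$ if $t=4/5$, and $J+W<ab$ if $0\le t\le2/3$.
\end{lemma}
\begin{proof}
By \eqref{eq:Hess} and symmetry, $J_{cc}=-\sqrt\Delta/(\pi Z^2)$ where $\Delta>0$. Fix $a,b$ and replace $z$ by $z(r)=xy-XYr$, where $t\le r\le1$. At $r=1$ we have $\gamma=\alpha+\beta$, so $J=ab$ and $J_c=0$ there. Integrating twice,
\[
ab-J=\frac{X^3Y^3}{4\pi Z^2}\,I,\qquad I=\int_t^1\frac{(r-t)\sqrt{1-r^2}}{\zeta(r)}\d r,
\]
where
\[
\zeta(r)=\frac{1-z(r)^2}{Z^2}=1+2\lambda(r-t)-\kappa(r-t)^2.
\]
For $t\ge0$, Lemma~\ref{lem:elem} gives $t^2\le1-\kappa(r^2-t^2)\le\zeta(r)\le(1+r)/(1+t)$. Also $\int_t^1(r-t)\sqrt{1-r}\d r=\frac4{15}(1-t)^{5/2}$.

At $t=4/5$ we obtain
\[
I\le\frac{4\sqrt2}{15}\,\frac{(1-t)^{5/2}}{t^2}<0.011<\chi(4/5).
\]
In the other direction, $I\ge\frac{2\sqrt2}{15}(1+t)(1-t)^{5/2}$. This exceeds $\chi(t)$ when $\frac{28\sqrt2}{15}(1-t)^{3/2}>t^2$. For $0\le t\le2/3$, the left side is more than $1/2$ and the right side is at most $4/9$.
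\end{proof}

In the next lemma, $c$ is held fixed when we differentiate.

\begin{lemma}\label{lem:strict}
At a point of $\Omega'$, the function $J$ is strict if $t\le0$, and $J+W$ is strict if $t\ge0$.
\end{lemma}
\begin{proof}
Write the function $\varphi$ in question in the form
\[
\pi\varphi_{aa}=-\frac YX\,U_1,\qquad\pi\varphi_{bb}=-\frac XY\,U_2,\qquad\pi\big(\varphi_{ab}-\tfrac12\big)=\Theta .
\]
Since $\pi^2/4<2.47$, it suffices to show that
\begin{equation}\label{eq:goal}
U_1,U_2>0,\qquad U_1U_2\ge\tfrac12,\qquad3U_1U_2+\Theta^2\ge2.48.
\end{equation}
For $\varphi=J$ we have $U_1=U_2=\sqrt{1-t^2}$ and $\Theta=\arcsin t$. If $-1/2\le t\le0$, then $3U_1U_2+\Theta^2\ge3-2t^2\ge5/2$, and \eqref{eq:goal} holds.

Now let $\varphi=J+W$ and $0\le t\le4/5$. We have
\begin{gather*}
t_x=\frac{y-xz}{X^3Y},\qquad t_{xx}=\frac{3xt_x}{X^2}-\frac z{X^3Y},\qquad t_{xy}=\frac{1-xyz}{X^3Y^3},\\
(y-xz)^2=X^2Z^2-\Delta,\qquad(y-xz)(x-yz)=XYZ^2t+z\Delta .
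\end{gather*}
Using these and the two identities in the proof of Lemma~\ref{lem:elem}, the chain rule gives
\begin{align*}
\pi W_{aa}&=\frac YX\Big[\chi''-q\big((1-t^2)\chi''+3t\chi'-3\chi\big)-6\kappa\chi-4\lambda\chi'\Big],\\
\pi W_{ab}&=t\chi''-2\chi'+\kappa\big(9t\chi+3(1-t^2)\chi'\big)+\lambda\big(9\chi-t\chi'+(1-t^2)\chi''\big).
\end{align*}
The formula for $W_{bb}$ is obtained by exchanging $x$ and $y$. Put $\tau=t^2\in[0,0.64]$ and
\[
R=\sqrt{1-\tau}+\frac{12\tau-2}{14},\qquad S=\sqrt{1-\tau}+\frac{\tau+3\tau^2}{14},\qquad e=\frac{6\kappa\tau(1-\tau)+8\lambda t(1-2\tau)}{14}.
\]
Then
\begin{gather*}
U_1=R+q(S-R)+e,\qquad U_2=R+p(S-R)+e,\\
\Theta=\arcsin t-\frac{t+2t^3}{7}+\frac{\kappa t(1-\tau)(6-3\tau)+\lambda(2-7\tau+7\tau^2)}{14}.
\end{gather*}
Since $2-7\tau+7\tau^2>0$ and $\lambda\ge-\kappa t$, the last numerator is at least $\kappa t(4-2\tau-4\tau^2)\ge0$. Also $\arcsin t\ge t+t^3/6+3t^5/40$. Hence
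\[
\Theta\geq t\big(\tfrac67-\tfrac5{42}\tau+\tfrac3{40}\tau^2\big)\geq0.8\,t .
\]
So \eqref{eq:goal} will follow once we show that
\begin{equation}\label{eq:goal2}
U_1,U_2>0\qquad\text{and}\qquad3U_1U_2\geq2.48-0.64\tau .
\end{equation}

The function $(1-\tau/2-\sqrt{1-\tau})/\tau^2$ is increasing, and is less than $1/5$ at $\tau=0.64$. So $\sqrt{1-\tau}\ge1-\tau/2-\tau^2/5$ in our range. It follows that
\[
R\geq\tfrac67+\tfrac3{14}\tau,\qquad1\geq S\geq1-\tfrac37\tau,
\]
and therefore
\begin{equation}\label{eq:RS}
3RS\geq\tfrac3{98}(84-15\tau-9\tau^2)\geq2.48-0.64\tau .
\end{equation}
In each of the two cases below we find $V_1,V_2>0$ with $U_1+U_2=V_1+V_2$ and $U_1U_2\ge V_1V_2$. This forces $U_1,U_2>0$, and it remains to bound $V_1V_2$.

\emph{Case 1: $z\ge0$.} Let $V_1=R+e$ and $V_2=R+(p+q)(S-R)+e$, so that $U_1U_2-V_1V_2=pq(S-R)^2\ge0$. By Lemma~\ref{lem:elem}, we have $0\le\lambda t\le1/4$ and
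\[
V_1\geq R-\tfrac4{25}\lambda t,\qquad V_2=S+\frac{\kappa(1-\tau)^2(2-3\tau)+\lambda t(4+6\tau-6\tau^2)}{14}\geq S+\tfrac27\lambda t .
\]
Both lower bounds are positive, and
\[
V_1V_2\geq RS+\lambda t\big(\tfrac{12}{49}-\tfrac4{25}-\tfrac2{175}\big)\geq RS.
\]
Now \eqref{eq:RS} gives \eqref{eq:goal2}.

\emph{Case 2: $z<0$.} Let $r=p+q-1=\kappa(1-\tau)-2\lambda t\in[0,1]$. Let $V_1=S+e$ and $V_2=R+r(S-R)+e$, so that $U_1U_2-V_1V_2=(1-p)(1-q)(S-R)^2\ge0$. We claim that
\[
e\geq rE,\qquad\text{where}\quad E=\frac{\tau(5\tau-1)}{7(1+\tau)}.
\]
Both sides are affine in $\lambda\in[-\kappa t,0]$. They agree at $\lambda=-\kappa t$, and at $\lambda=0$ the claim follows from $3(1+\tau)\ge5\tau-1$. Hence
\[
V_1\geq(1-r)S+r(S+E),\qquad V_2\geq(1-r)R+r(S+E).
\]
Moreover,
\[
S+E\geq1-\frac{4\tau-2\tau^2}{7(1+\tau)}\geq1-\frac{0.63+0.8\tau}{7}=0.91-\tfrac4{35}\tau>0.
\]
The second step here amounts to $2.8\tau^2-2.57\tau+0.63\ge0$, and this quadratic has negative discriminant. Thus $3(S+E)^2\ge2.4843-0.624\tau$. By the weighted AM--GM inequality, $V_1V_2\ge(RS)^{1-r}(S+E)^{2r}$. Together with \eqref{eq:RS}, this gives \eqref{eq:goal2}.
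\end{proof}

It remains to deal with the walls of $\Omega$. For $P$ in the open cube, let $P^*\in\Omega$ be obtained by sorting $|x|,|y|,|z|$ in decreasing order and giving the last entry the sign of $xyz$. The map $P\mapsto P^*$ is continuous, fixes $\Omega$ pointwise, and preserves every symmetric function.

\begin{lemma}\label{lem:fold}
Let $P_0\in\Omega$ with $t(P_0)<4/5$. Let $W_0$ be the function $0$ if $t(P_0)<0$, and the function $W$ otherwise. For all $P$ near $P_0$, we have $P^*\in\Omega'$ and $W^+(P^*)\le W_0(P)$.
\end{lemma}
\begin{proof}
By continuity, only the inequality in the case $t(P_0)\ge0$ needs proof. The functions $\Delta$ and $\Pi=XYZ$ are symmetric and positive near $P_0$, and
\[
W=\frac{\Delta\Pi}{56\pi}\cdot\frac{t^2}{Z^3},\qquad t^2=1-\frac{\Delta Z^2}{\Pi^2}.
\]
Passing from $P$ to $P^*$ does not decrease $Z$, so it does not increase $W$. Finally $W^+\le W$ where $\Delta>0$.
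\end{proof}

\section{Proofs of the main inequality and the growth theorem}\label{sec:proofs}

Both theorems follow from the next statement.

\begin{theorem}\label{thm:barrier}
If $G$ is a compact connected group with no quotient isomorphic to $\TT$, then $M_G\le J+W^+$ on $\Omega'$.
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:Lie}, we may assume that $G$ is a semisimple Lie group. Suppose $M_G-J-W^+$ is positive somewhere on $\Omega'$. This function is continuous and at most $a$, and $\Omega'\cap\{a\ge\delta\}$ is compact for every $\delta>0$. So it attains a positive maximum at some $P_0\in\Omega'$. Since $M_G\le ab$, Lemma~\ref{lem:gap} shows that $t(P_0)<4/5$.

Let $W_0$ be as in Lemma~\ref{lem:fold}. The function $M_G-J$ is symmetric, so for $P$ near $P_0$,
\[
(M_G-J-W_0)(P)\leq(M_G-J-W^+)(P^*)\leq(M_G-J-W_0)(P_0).
\]
Fix $c$ at its value at $P_0$. Then $M_G(\cdot,\cdot,c)$ is the profile of the family $\cF(c)$, and $J+W_0$ is strict at $P_0$ by Lemma~\ref{lem:strict}. Proposition~\ref{prop:dich} gives $M_G(P_0)\le J(P_0)$. This is a contradiction, because $W^+(P_0)\ge0$.
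\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
On the boundary of the cube both sides equal $abc$. In the interior, \eqref{eq:range} says that $x\ge yz$, $y\ge zx$ and $z\ge xy$. Adding the first two gives $x+y\ge0$, and the other pairwise sums are nonnegative in the same way. If $x<0$, then $y,z>0$, contrary to $x\ge yz$. So $x,y,z\ge0$. Sorting them gives a point of $\Omega$ with $t\le0$, and Theorem~\ref{thm:barrier} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:growth}]
(i) We have $AB\subseteq G\setminus C^{-1}$. Hence $M_G(a,b,1-c)=ab$ and $a,b\le1-c$. Since also $a,b\le c$, the point $(a,b,1-c)$ lies in $\Omega$, after exchanging $a$ and $b$ if necessary. If $t\le2/3$ at this point, then $J+W^+<ab$. This follows from Lemma~\ref{lem:J} when $t<0$, and from Lemma~\ref{lem:gap} otherwise. It contradicts Theorem~\ref{thm:barrier}. So $t>2/3$, that is, $2c-1<xy-\frac23XY$. This is the stated inequality.

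(ii) Let $C=(G\setminus A^2)^{-1}$, so that $c=1-\mu(A^2)$. We may assume $a,c>0$. If $c\ge a$, then (i) gives
\[
1-a\geq\mu(A^2)>\tfrac{10}3\,a(1-a),
\]
and in particular $a<3/10$. If $c<a\le3/10$, then $\mu(A^2)>1-a\ge\frac{10}3a(1-a)$. For $a\le3/10$ this is the larger of the two claimed bounds, so we are done in that range.

If $a>3/10$, then $c<a$, and we apply (i) to the triple $(C,A,A)$. It gives $(1-2a)(1-c)>\frac43\sqrt{a(1-a)c(1-c)}$. Squaring and rearranging,
\[
\mu(A^2)>\frac{16a(1-a)}{9-20a(1-a)}=2a+\frac{2(10a-1)}{9-20a(1-a)}\,a(1-2a).
\]
The denominator lies in $[4,24/5]$ and $10a-1\ge2$. Both bounds follow.
\end{proof}

\section{The inverse problem}\label{sec:inverse}

We first treat equality in Theorem~\ref{thm:circle}. Write $K_v\le\SO$ for the stabilizer of a unit vector $v$.

\begin{lemma}\label{lem:rigid}
Let $G=\SO$, let $K$ be a circle subgroup, and let $h\in\cF(c)$ with $0<c<1$. Let $M$ be the profile of the single kernel $(g,k)\mapsto h(g)$. If $M(a,b)=J(a,b,c)$ at some point with $\Delta>0$, then $h$ is almost everywhere the indicator of a tube.
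\end{lemma}
\begin{proof}
\emph{Step 1: $M=J$ on the open ellipse $O=\{(a,b):\Delta>0\}$.} We use Hopf's argument for the strong maximum principle. By Theorem~\ref{thm:circle}, $J-M\ge0$. If $J-M$ is not identically zero on $O$, there is a closed disk in $O$, with center $P_1$ and radius $r$, in which its only zero is a boundary point $P_0$. Put
\[
\Psi(P)=\exp(-n|P-P_1|^2)-\exp(-nr^2),\qquad\mathcal L=\frac XY\,\partial_a^2+2\cos\Gamma\,\partial_a\partial_b+\frac YX\,\partial_b^2 .
\]
The operator $\mathcal L$ is elliptic on $O$. So for large $n$ we have $\mathcal L\Psi>0$ on a small closed disk $\mathcal D\subseteq O$ centered at $P_0$, on which also $M>abc$. Let $\varphi=J-\delta\Psi$. For small $\delta>0$, the function $M-\varphi$ is negative on $\partial\mathcal D$ and zero at $P_0$, so it has a maximum inside $\mathcal D$. By \eqref{eq:Hess}, on $\mathcal D$ we have $\varphi_{aa},\varphi_{bb}<0$ and
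\[
\sqrt{\varphi_{aa}\varphi_{bb}}-\frac{\sin(\pi\varphi_{ab})}{\pi}=\frac\delta2\,\mathcal L\Psi+O(\delta^2)>0.
\]
This contradicts Proposition~\ref{prop:circle}. By continuity, $M=J$ on $\partial O$ as well.

\emph{Step 2: $h$ is invariant under a circle on each side.} Identifying $G/K$ with $S^2$, we have
\[
M(a,b)=\max\iint h(g)F_1(gv)F_2(v)\d\sigma(v)\d g,
\]
over $F_1,F_2:S^2\to[0,1]$ with integrals $a,b$. The maximum exists by weak compactness. Let $h_v:S^2\to[0,1]$ be the density of the image of $h\d g$ under $g\mapsto gv$. It has integral $c$ and depends continuously on $v$ in $L^2$.

Take $\beta_j\downarrow0$ and $\alpha_j=\gamma+\beta_j$. The corresponding points $(a_j,b_j)$ lie on $\partial O$, and $M=J=b_jc$ there. For a maximizing pair, let $\Sigma_j$ be the closed support of $F_2$. Then $\sigma(\Sigma_j)\ge b_j$, and $\int h_v(1-F_1)\d\sigma=0$ for every $v\in\Sigma_j$. So
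\begin{equation}\label{eq:supp}
\text{all $h_v$ with $v\in\Sigma_j$ vanish a.e.\ outside one set of measure at most $a_j$.}
\end{equation}
Pass to a subsequence along which $\Sigma_j$ has a Hausdorff limit $\Sigma$. Since $a_j\to c$, the Cauchy--Schwarz inequality gives $\|\frac12(h_v+h_{v'})\|_2^2\ge c$ for all $v,v'\in\Sigma$. So these averages are indicators, and there is one set $E\subseteq S^2$ with $h(g)=\e_E(gv)$ a.e.\ for every $v\in\Sigma$.

Two distinct circles generate $G$, and $h$ is not constant. So either $\Sigma=\{v\}$, or $\Sigma=\{v,-v\}$ and $E=-E$. The same argument applies to $\check h$, whose profile is $M(b,a)$. It shows that $E$ is invariant under some $K_u$.

\emph{Step 3: $E$ is a cap.} Let $\bar E$ be the closed support of $\e_E$. Choose $v_j\in\Sigma_j$ as far as possible from $\Sigma$, at distance $\vartheta_j\to0$. Comparing measures gives $\beta_j\le(|\Sigma|^{1/2}+o(1))\vartheta_j$. The value $h_{v_j}(u')$ is the proportion of the circle of radius $\vartheta_j$ about $u'$ that lies in $E$. As $E$ is $K_u$-invariant, this is positive throughout the open $\vartheta_j$-neighborhood of $\bar E$, except possibly within distance $\vartheta_j$ of $\pm u$. Write $\psi(r)=\sqrt{r(1-r)}$. By \eqref{eq:supp}, this neighborhood has measure at most
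\[
a_j+O(\vartheta_j^2)\leq c+\big(|\Sigma|^{1/2}\psi(c)+o(1)\big)\vartheta_j .
\]
In particular $\sigma(\bar E)=c$. Label each $K_u$-orbit by the measure of the cap about $u$ that it bounds. The complement of $\bar E$ then corresponds to disjoint intervals $(r_i,r_i')\subseteq(0,1)$ of total length $1-c$. The neighborhood extends a distance $\vartheta_j$ into each of them, at each end other than $0$ or $1$. Hence
\begin{equation}\label{eq:per}
\sum_i\big(\psi(r_i)+\psi(r_i')\big)\leq|\Sigma|^{1/2}\psi(c).
\end{equation}
The function $\psi$ is strictly subadditive and satisfies $\psi(1-r)=\psi(r)$. So any disjoint family of intervals of total length $1-c$ satisfies
\begin{equation}\label{eq:per2}
\sum_i\big(\psi(r_i)+\psi(r_i')\big)\geq\sum_i\psi(r_i'-r_i)\geq\psi(c),
\end{equation}
with equality throughout only for a single interval with an end at $0$ or $1$. If $|\Sigma|=1$, we conclude that $E$ is a cap.

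If $|\Sigma|=2$, our family is symmetric about $1/2$. Apply \eqref{eq:per2} to its part in $(0,1/2)$, dilated by the factor $2$. Since $\psi(r)>\psi(2r)/\sqrt2$ for $0<r<1/2$, the left side of \eqref{eq:per} exceeds $\sqrt2\,\psi(c)$. So this case does not occur.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:equal}]
The operations in \eqref{eq:perm} preserve the form of the conclusion. So we may assume that $P_0=(a,b,c)$ lies in $\Omega$, with $-1/2\le t\le0$. In particular $\Delta>0$. Let $M$ be the profile of $\{\e_C\}$ for the trivial subgroup. By Theorem~\ref{thm:barrier} and Lemma~\ref{lem:fold}, we have $M\le M_G\le J+W_0$ near $(a,b)$, with equality at $(a,b)$.

Proposition~\ref{prop:dich} now provides $H$-invariant pairs $f_1,f_2$ with $(\int f_1,\int f_2)\to(a,b)$ and $T(f_1,f_2,\e_C)\to J(P_0)$. Here $H\ne G$ for small $\varepsilon$, because $J>abc$. The substitution $(f_1,f_2)\mapsto(f_1(\cdot\,g),f_2(g^{-1}\cdot))$ conjugates $H$ and preserves $T$. By Lemma~\ref{lem:codim}, we may thus assume that $H=\rho^{-1}(K)$ is fixed along a subsequence. By Theorem~\ref{thm:circle} and Lemma~\ref{lem:rigid}, the average $h$ of $\e_C$ over the fibers of $\rho$ is the indicator of a tube $D_c(u,w)$. Hence $C=\rho^{-1}(D_c(u,w))$ up to a null set.

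Let $\bar f_1$ be the average of $\e_A$ over the fibers of $\rho$ and over left translation by $K_u$. Let $\bar f_2$ be the average of $\e_B$ over the fibers of $\rho$ and over right translation by $K_w$. Then $T(\bar f_1,\bar f_2,h)=J(P_0)$. In each of the two other forms of $T$ in \eqref{eq:perm}, the first argument is now right invariant and the second is left invariant under a common circle. So Lemma~\ref{lem:rigid} shows that $\bar f_1$ and $\bar f_2$ are indicators of tubes. By their invariance, these tubes have the form $D_a(u,v)$ and $D_b(v',w)$. Therefore $A$ and $B$ are their preimages, up to null sets.

Finally, with $\ell$ as in the proof of Lemma~\ref{lem:J},
\[
T(A,B,C)=\int_{\angle(u',v)\le\alpha}\ell\big(\angle(u',v')\big)\d\sigma(u').
\]
The function $\ell$ is nonincreasing, and $\ell'(\alpha)<0$ because $\Delta>0$. So this integral equals $J(a,b,c)$ only when $v=v'$.
\end{proof}

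\end{document}
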